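\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsmath,fullpage}

\newtheorem{lem}{Lemma}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\def\R{\mathbb{R}}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title{Long Cycles in Polytopes:\\ A Polynomial Bound in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The circumference of a convex polytope is the length of a longest cycle in its
graph. In 1963, Moon and Moser constructed $d$-polytopes with $n$ vertices and
circumference $O(n^{\log_d2})$. Chen and Yu proved a matching lower bound for
$d=3$. We prove a polynomial lower bound in every dimension: each $d$-polytope
with $n$ vertices has circumference at least $n^{\varepsilon/d}$, where
$\varepsilon>0$ is an absolute constant. This is best possible up to the value of
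$\varepsilon$, so the shortness exponent of $d$-polytopes is $\Theta(1/d)$.
\end{abstract}

\section{Introduction}

The \emph{circumference} $c(P)$ of a convex polytope $P$ is the length of a
longest cycle in its graph. How small can it be, for a $d$-polytope with $n$
vertices? Following Gr\"unbaum and Walther~\cite{GW}, the \emph{shortness
exponent} $\sigma_d$ is the lower limit of $\log c(P)/\log n$, over all such
polytopes, as $n\to\infty$. In 1962, Gr\"unbaum and Motzkin~\cite{GM} showed that
$\sigma_d<1$ for each $d\ge3$. Moon and Moser~\cite{MM} improved this to
$\sigma_d\le\log_d2$, by repeatedly stacking a new vertex on every facet.
Stacking once on every facet of a cyclic polytope gives
$\sigma_d\le1/\lfloor d/2\rfloor$, which is better when $d\ge6$; for this
construction, see~\cite{barnette} and~\cite[Section 17.1]{grunbaum}. Recently,
Pineda-Villavicencio~\cite{PV} showed that when $d\ge4$ the circumference can be
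$O(\sqrt n)$ even for polytopes of any prescribed connectivity $r\ge d$.

Much less is known about lower bounds. Chen and Yu~\cite{CY} proved that
$\sigma_3=\log_32$, as Moon and Moser had conjectured. Polynomial bounds also hold
for 3-connected graphs of bounded degree~\cite{JW}, and hence for simple
polytopes, and for 3-connected graphs with no $K_{3,t}$ minor~\cite{CYZ}. These
results do not cover general polytopes in any dimension $d\ge4$, where every large
complete graph is the graph of a polytope. To our knowledge, it has remained open
for every $d\ge4$ whether $\sigma_d$ is positive. In this paper we show that it
is, and we determine its order of magnitude.

\begin{thm}
\label{main-thm}
Let $P$ be a $d$-polytope, with $d\ge3$. For every set $X$ of at least three
vertices of $P$, some cycle in the graph of $P$ contains at least
$|X|^{1/(10^6d)}$ vertices of $X$. In particular,
$$\frac1{10^6d}\le\sigma_d\le\frac1{\lfloor d/2\rfloor}.$$
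\end{thm}

We do not optimize the constant, and we do not determine $\sigma_d$ exactly.
Sections~\ref{gadget-sec} and~\ref{sub-sec} contain our geometric and
graph-theoretic tools, and Section~\ref{proof-sec} proves the lower bound.
Section~\ref{short-sec} shows that the upper bound persists for every prescribed
connectivity.

Our proof loosely resembles, in reverse, the substitution construction that Cranston, Lidick\'y, Liu,
and Shantanam~\cite{CLLS} used for planar Tur\'an numbers. They take Moon--Moser
triangulations as \emph{gadgets}, each with three specified vertices of
attachment, and substitute them into a sparse graph. A cycle in the result is then
governed by two things: which gadgets it visits, and how long it can stay in each.
In our setting, we show that almost all of a counterexample splits into
pieces with few neighbors, and that each such piece contains a large gadget with
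only $d+1$ points of attachment. By induction, these pieces contain long cycles.
We then substitute the cycles into a path, or join two of them, to get a longer
cycle.

A path may have just one vertex, and \emph{disjoint} means vertex-disjoint. A
vertex set $B$ of a graph $H$ is \emph{connected} if $H[B]$ is nonempty and
connected, and $N(B)$ denotes the set of vertices of $H-B$ with a neighbor in $B$.
A vertex set $U$ is \emph{inseparable} in a graph $G$ if, for every set $W$ of at
most two vertices, all of $U\setminus W$ lies in one component of $G-W$.

We use the following facts about polytopes; see~\cite[Chapters 3 and 4]{ziegler}.
The graph of a $d$-polytope is $d$-connected (Balinski's Theorem), and is planar
if $d=3$. Each vertex that does not maximize a linear function has a neighbor
where the function is larger. So the vertices in an open halfspace, if there are
any, form a connected set. Throughout, we fix $d\ge3$.

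\section{Cutting a Polytope into Gadgets}
\label{gadget-sec}

Our induction needs a class of graphs that includes the graphs of $d$-polytopes,
and that we can return to after cutting out a piece. So we allow $d+1$ points of
attachment, which do not belong to the graph.

\begin{defn}
\label{gadget-defn}
Let $Z$ be the vertex set of a $d$-simplex in $\R^d$. Let $V$ be a finite set,
disjoint from $Z$, such that each point of $V$ is a vertex of $P:=\conv(V\cup Z)$.
The subgraph $H$ of the graph of $P$ induced by $V$ is a \emph{gadget}.
\end{defn}

The points of $Z$ need not be vertices of $P$. By placing $Z$ in the interior, we
see that the graph of every $d$-polytope is a gadget. In this section, $V$, $Z$,
and $P$ always refer to the gadget $H$.

Our first lemma replaces all the neighbors of a piece by a single simplex. Its
proof triangulates a polar polytope from a vertex, a standard device in
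computational geometry; see~\cite{clarkson}.

\begin{lem}
\label{cut-lem}
Let $H$ be a gadget, let $m\ge4$, and let $X\subseteq B\subseteq V(H)$ with
$|N(B)|\le m$. Some subgraph of $H[B]$ is a gadget that contains at least
$|X|/m^{2d}$ vertices of $X$.
\end{lem}

\begin{proof}
First, each $j$-polytope with at most $j+1+m$ facets is a union of at most
$(m+1)^j$ simplices of dimension $j$. Indeed, a vertex lies on at least $j$
facets, so the polytope is a union of pyramids with that apex over at most $m+1$
facets. Each of these facets has at most $j+m$ facets of its own, so the claim
follows by induction on $j$.

Let $Y:=N(B)\cup Z$, and put the origin in the interior of $\conv Z$. The polar
$Y^\circ:=\{a: a\cdot y\le1 \text{ for all } y\in Y\}$ is a $d$-polytope with at
most $d+1+m$ facets, and has the origin in its interior. So its boundary is a
union of $(d-1)$-simplices, whose number is at most
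$$(d+1+m)(m+1)^{d-1}\le(2m+2)^d\le m^{2d}.$$
For each $x\in X$, choose $a_x$ with $a_x\cdot x=1$ and $a_x\cdot p<1$ for all
other $p\in P$. Now $a_x$ is in the interior of $Y^\circ$. Hence, for one of our
simplices, with vertices $a_1,\ldots,a_d$, we have $a_x=\sum\lambda_ia_i$ with all
$\lambda_i\ge0$ and $\sum\lambda_i<1$. Fix a simplex that serves in this way for a
set $X'\subseteq X$ with $|X'|\ge|X|/m^{2d}$.

Since $a_1,\ldots,a_d$ are linearly independent, for large $M$ the set
$$\Delta:=\Bigl\{p: a_i\cdot p\le1 \text{ for all } i, \text{ and }
\sum a_i\cdot p\ge-M\Bigr\}$$
is a $d$-simplex containing $Y$. Let $Z'$ be its vertex set, let
$P':=\conv(B\cup Z')$, and let $V'$ be the set of vertices of $P'$ not in $Z'$. So
$V'\subseteq B$, and $V'$ and $Z'$ define a gadget $H'$. If $x\in X'$, then
$a_x\cdot p<1$ for all $p\in\Delta\cup(B\setminus\{x\})$. Thus $X'\subseteq V'$.

It remains to check that each edge $uv$ of $H'$ is an edge of $P$. Take a linear
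function that is maximized over $P'$ exactly on the segment $uv$. All neighbors of
$u$ in $P$ lie in $B\cup Y\subseteq P'$. So $u$ also maximizes this function over
$P$, and the face of $P$ where it is maximized contains $u$ and $v$. Now $u$ has a
neighbor in that face. This neighbor lies in $P'$, and hence on the segment $uv$.
So it is $v$.
\end{proof}

Deleting a few vertices from a gadget can destroy its 3-connectivity. We next show
that this happens only along a few paths.

\begin{lem}
\label{paths-lem}
Let $H$ be a gadget, let $m\ge4$, and let $Y\subseteq V(H)$ with $|Y|\le m$. There
is a family of at most $m^{2d}/2$ paths in $H-Y$ such that, for every set $W$ of at
most two vertices, each component of $H-Y-W$ meets one of these paths.
\end{lem}

\begin{proof}
We may assume that $m$ is an integer. Consider an affinely independent set
$R\subseteq Y\cup Z$ of size $d-2$. Let $\pi:\R^d\to\R^3$ be a linear surjection
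that maps $R$ to a single point $o$. By Carath\'eodory's Theorem, $o$ is a convex
combination, with positive coefficients, of a set $T$ of at most four vertices of
the 3-polytope $\pi(P)$. Fix $u\in T$. The graph of $\pi(P)$ is planar and
3-connected, so deleting $u$ leaves a facial cycle through all neighbors of $u$.
Let $u_1\cdots u_s$ be a path through all these neighbors.

We lift this path to $P$. The preimages in $P$ of the vertex $u_i$ and of the edge
$u_iu_{i+1}$ are faces; call them $F_i$ and $E_i$. For each $i<s$, take a shortest
path from $F_i$ to $F_{i+1}$ in the graph of $E_i$, and join consecutive paths
within the faces $F_i$. This gives a path in the graph of $P$ with a vertex over
each $u_i$. Also take a one-vertex path over each vertex of $T$. Deleting
$Y\cup Z$ from these paths leaves at most $d+m+6$ paths in $H-Y$. Over all choices
of $R$, the number of paths is at most
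$$(d+m+6)\binom{d+m+1}{d-2}\le d(m+4)\cdot(m+4)^{d-2}\le(2m+8)^{d-1}\le m^{2d}/2.$$

Now let $x$ be a vertex of $H-Y-W$. Since $x$ is a vertex of $P$, it lies outside
the $d$-polytope $\conv(Y\cup Z\cup W)$. So some facet of this polytope is given by
an inequality $\varphi\le\alpha$ with $\varphi(x)>\alpha$. That facet contains $d$
affinely independent points of $Y\cup Z\cup W$, so it contains a set $R$ as above.
For this $R$ we can write $\varphi=\psi\circ\pi$, with $\psi$ linear and
$\psi(o)=\alpha$. If no vertex of $T$ has $\psi>\alpha$, then $\psi(u)=\alpha$. In
that case some neighbor of $u$ has $\psi>\alpha$, because $\psi(\pi(x))>\alpha$.
Either way, one of our paths has a vertex with $\varphi>\alpha$. The vertices of
$P$ with $\varphi>\alpha$ form a connected set that contains $x$ and avoids
$Y\cup Z\cup W$, so we are done.
\end{proof}

\begin{cor}
\label{paths-cor}
Let $H$, $m$, and $Y$ be as in Lemma~\ref{paths-lem}.
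\begin{enumerate}
\item[(i)] Every family of disjoint connected sets in $H-Y$, each with at most one
neighbor outside $Y$, has at most $m^{2d}$ members.
\item[(ii)] There is a family of at most $m^{4d}$ paths in $H-Y$ such that each
connected set in $H-Y$ that avoids them all is inseparable in $H-Y$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $\mathcal P$ be the family from Lemma~\ref{paths-lem}, and let
$t:=|\mathcal P|$. Each set in (i) meets a path of $\mathcal P$. Since the set has
at most one neighbor in $H-Y$, it contains an end of that path. There are at most
$2t$ ends, which proves (i).

For (ii), consider each two distinct ends $e,e'$ of paths of $\mathcal P$ that lie
in the same component of $H-Y$. By following the chain of blocks from $e$ to $e'$,
choose two $e,e'$-paths in $H-Y$ such that each common inner vertex separates $e$
from $e'$. Together with $\mathcal P$, this gives at most $4t^2\le m^{4d}$ paths.

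Let $B$ be a connected set avoiding all these paths, let $|W|\le2$, and let
$x,y\in B\setminus W$. We must connect $x$ to $y$ in $H-Y-W$. This is trivial if
$W$ avoids $B$. Otherwise $W_0:=W\setminus B$ has at most one vertex, and our paths
meet $W$ only in $W_0$. The component of $x$ in $H-Y-W$ meets a path of
$\mathcal P$. Following that path away from $W_0$, we see that the component
contains an end $e$. Likewise, the component of $y$ contains an end $e'$, and we
may assume that $e\ne e'$. Since $B$ connects $x$ to $y$ and avoids $W_0$, the set
$W_0$ does not separate $e$ from $e'$. So one of the two chosen $e,e'$-paths avoids
$W_0$, and hence avoids $W$.
\end{proof}

\section{Substituting Cycles into a Path}
\label{sub-sec}

Suppose that a cycle is joined to a path $Q$ by two disjoint paths. We can then
substitute either arc of the cycle for a segment of $Q$. We will need to make many
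such substitutions at once.

\begin{defn}
An \emph{ear} of a path $Q$ is a path that has two distinct ends on $Q$, and has no
other vertex and no edge in $Q$.
\end{defn}

\begin{lem}
\label{ear-lem}
If a path $Q$ has $t$ disjoint ears, then some path contains at least $t^{1/3}$ of
these ears.
\end{lem}

\begin{proof}
The ends of each ear bound an interval of $Q$. Either at least $t^{1/3}$ of these
intervals are disjoint, or at least $t^{2/3}$ of them share a vertex. In the first
case, replace each of the disjoint intervals by its ear. In the second case, all
left ends of these intervals precede all right ends. Order the intervals by their
left ends. By the Erd\H{o}s--Szekeres Theorem, at least $t^{1/3}$ of them have
their right ends in monotone order. Their ears are the rungs of a ladder whose
sides are disjoint subpaths of $Q$, and a zigzag path uses every rung.
\end{proof}

We must also turn paths back into cycles. Bondy and Locke~\cite{BL} showed that in
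a 3-connected graph this costs only a constant factor in length. We need a version
that counts marked vertices, so we give a proof.

\begin{lem}
\label{close-lem}
Let $G$ be a graph with some vertices marked, such that each cycle has at most
$\gamma$ marked vertices, where $\gamma\ge1$. If the ends of a path $Q$ form an
inseparable set, then $Q$ has at most $10\gamma$ marked vertices.
\end{lem}

\begin{proof}
Let $x$ and $y$ be the ends of $Q$. The lemma is clear if they are equal or
adjacent. Otherwise, Menger's Theorem gives three internally disjoint $x,y$-paths,
which we call \emph{strands}. Choose them with as few edges outside $Q$ as
possible, orient them from $x$ to $y$, and let $\Theta$ be their union. A
\emph{rung} is a subpath of $Q$ that has two distinct ends in $\Theta$, and has no
other vertex and no edge in $\Theta$. Now $\Theta$ is a union of two cycles, and
each rung lies on a cycle. So $\Theta$, together with the first and last rungs
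along $Q$, has at most $4\gamma$ marked vertices. Assign the other rungs
alternately to two families. Each family consists of disjoint paths that avoid $x$
and $y$. It suffices to show that such a family $\mathcal R$ has at most $3\gamma$
marked vertices.

Form a digraph on $\mathcal R$, with loops allowed. It has an arc from $R$ to $R'$
for each directed segment of a strand that goes from an end of $R$ to an end of
$R'$ and has no inner vertex in a rung of $\mathcal R$. Suppose it has a directed
cycle $R_1\cdots R_t$, whose segments arrive at $R_i$ at $b_i$ and leave it at
$a_i$. Delete from $\Theta$ the edges and inner vertices of these segments, and
whenever $a_i\ne b_i$ add $R_i$, oriented from $a_i$ to $b_i$. The degrees of $x$
and $y$ are unchanged, and every other vertex has equal indegree and outdegree, at
most 1. So we again have three internally disjoint $x,y$-paths. The deleted
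segments and added rungs form a 2-regular graph, so one of its edges is not in $Q$.
This must be a deleted edge, since all added edges are in $Q$. That contradicts our
choice of strands.

Thus the digraph is acyclic. So no rung of $\mathcal R$ has both ends on one
strand, and we can order $\mathcal R$ so that each strand meets rungs in increasing
order. For each pair of strands, some $x,y$-path zigzags through all rungs of
$\mathcal R$ between them, and the third strand closes this path to a cycle. These
three cycles cover $\mathcal R$.
\end{proof}

When few substitutions are possible, we will get small separators instead. For this
we use a theorem of Chudnovsky, Geelen, Gerards, Goddyn, Lohman, and Seymour; see
also~\cite{KKM}.

\begin{thm}[\cite{CGGGLS}]
\label{apath-thm}
Let $Q$ be a path in a graph, let $F$ be a set of edges not in $Q$, and let $t\ge0$
be an integer. Either $Q$ has $t+1$ disjoint ears that each contain an edge of $F$,
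or some set of at most $2t$ vertices meets every such ear.
\end{thm}

The result in~\cite{CGGGLS} gives this alternative for paths of nonzero weight with
both ends in a set $A$, in an oriented graph with edges labelled by a group. To get
Theorem~\ref{apath-thm}, take $A:=V(Q)$, label the edges of $F$ by distinct
generators of a free abelian group, and label all other edges by 0. Each path of
nonzero weight then contains an ear with an edge of $F$.

\begin{lem}
\label{sep-lem}
Let $H$ be a gadget with a family of disjoint subgraphs, called \emph{anchors},
each of which is a vertex or an edge. Suppose that no path of $H$ contains more
than $q$ anchors, where $q\ge1$, and let $m:=4q^3$. For each path $Q$ of $H$, there
are disjoint connected sets $B_1,\ldots,B_t$ and a vertex set $S$ such that
\begin{enumerate}
\item[(i)] $t\le m^{2d}$ and $|S|\le2m^{2d}$;
\item[(ii)] each $B_i$ avoids $Q$ and has $|N(B_i)|\le m$; and
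\item[(iii)] each connected set containing an anchor either meets $S$ or lies in
some $B_i$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $F$ consist of the edge anchors not in $Q$, and all edges incident to vertex
anchors not in $Q$. Each ear with an edge of $F$ contains an anchor. So, by
Lemma~\ref{ear-lem}, at most $q^3$ such ears are disjoint. By
Theorem~\ref{apath-thm}, some set of at most $2q^3$ vertices meets them all. Form
$Y$ from this set by adding one vertex of each anchor contained in $Q$. Now
$|Y|\le3q^3\le m-1$.

Call a connected set \emph{pendant} if it avoids $Y$ and $Q$, and has at most one
neighbor outside $Y$. We claim that each anchor avoiding $Y$ meets a pendant set.
If the anchor is a vertex $u$, then $H-Y$ has no two paths from $u$ to $Q$ that
share only $u$, since these would give an ear through $u$. By Menger's Theorem, at
most one vertex, other than $u$, suffices to separate $u$ from $Q$ in $H-Y$. If the
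anchor is an edge $uv$, then likewise $H-Y$ has no two disjoint paths from
$\{u,v\}$ to $Q$, so a set of at most one vertex meets all such paths. In both
cases, after we delete $Y$ and the separator, some vertex of the anchor remains,
and its component is pendant.

Let $B_1,\ldots,B_t$ be the maximal pendant sets. If two of them intersect, then
each contains the unique neighbor of the other outside $Y$. So their union is
pendant, a contradiction. Thus they are disjoint, and $t\le m^{2d}$ by
Corollary~\ref{paths-cor}(i). Now $S:=Y\cup\bigcup_iN(B_i)$ has the desired
properties.
\end{proof}

We will choose $Q$ by the next lemma, a folklore version of Gy\'arf\'as's path
argument.

\begin{lem}
\label{half-lem}
For each vertex set $U$ in a nonempty graph $H$, there is a path $Q$ such that each
component of $H-V(Q)$ has at most $|U|/2$ vertices of $U$.
\end{lem}

\begin{proof}
Call a component \emph{heavy} if it has more than $|U|/2$ vertices of $U$. We may
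assume that $H$ has a heavy component, and we start $Q$ at one of its vertices. As
long as $H-V(Q)$ has a heavy component $D$, we extend $Q$ to a neighbor $v$ of its
last vertex in $D$. We can always continue, since the next heavy component, if any,
is a component of $D-v$, and so contains a neighbor of $v$.
\end{proof}

\section{Proving the Lower Bound: Tiles at Every Scale}
\label{proof-sec}

Let $c:=1/(10^6d)$. A gadget need not be 3-connected, so in our induction we let
the cycle use a larger graph. Taking both $G$ and $H$ to be the graph of a
$d$-polytope, the next theorem gives the lower bound in Theorem~\ref{main-thm}.

\begin{thm}
\label{gadget-thm}
Let a gadget $H$ be a subgraph of a graph $G$, with $V(H)$ inseparable in $G$. If
$n\ge3$ vertices of $H$ are marked, then some cycle of $G$ has at least $n^c$
marked vertices.
\end{thm}

For the rest of this section, fix a counterexample with $n$ minimum. The
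\emph{weight} of a vertex set or subgraph is its number of marked vertices. All
connected sets and neighborhoods are taken in $H$. Some cycle of $G$ has weight at
least 2: either three marked vertices form a triangle, or two are nonadjacent and
Menger's Theorem applies. So $n>2^{1/c}$. Further, Lemma~\ref{close-lem} shows that
\begin{equation}
\label{path-eq}
\text{each path of $H$ has weight at most $10n^c$.}
\end{equation}

\begin{defn}
Let $A:=16d$ and $k_0:=2^{600}$. A \emph{scale} is a number $k$ in the sequence
$k_0,k_0^5,k_0^{25},\ldots$ with $k^{4A}\le n$. A \emph{$k$-tile} is a connected
set $B$ with $|N(B)|\le k$ whose weight is at least $n/k^{2A}$ and at most $n/k^A$.
\end{defn}

Note that $Ac=1/62500$. Also, $k_0$ and $k_0^5$ are scales, since
$k_0^{20A}=2^{192000d}<2^{1/c}$. Our goal is to find two disjoint $k_0$-tiles, each
containing a cycle of weight nearly $n^c$. We get there by working from the
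lightest tiles toward the heaviest. At each scale, a path through many tiles would
allow enough substitutions to contradict~\eqref{path-eq}. So instead we have small
separators, and these give the tiles at the next scale.

\begin{lem}
\label{tile-lem}
The following hold for every scale $k$.
\begin{enumerate}
\item[(a)] If $k^5$ is a scale, $B$ is a $k$-tile, and $Q$ is a path of $H$, then
$B$ contains a $k^5$-tile that avoids $Q$ and is inseparable in $H[B]$.
\item[(b)] If $k^5$ is a scale and $B$ is a $k$-tile, then $H[B]$ has a cycle of
weight at least $n^c/k^{11Ac}$.
\item[(c)] Each $k$-tile $B$ can be assigned a vertex or edge of $H[B]$, its
\emph{anchor}, so that no path of $H$ contains the anchors of more than $k^{1/20}$
disjoint $k$-tiles.
\item[(d)] No path of $H$ meets more than $k^d$ disjoint $k$-tiles.
\item[(e)] Some family of disjoint $k$-tiles covers all but at most $n/k^{A/2}$
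marked vertices.
\end{enumerate}
\end{lem}

\begin{proof}
There are finitely many scales, so we may assume that all five statements hold for
each scale larger than $k$. We prove them for $k$ in order.

\medskip
\noindent(a) Take the family of $k^5$-tiles given by (e). It leaves uncovered a
weight of at most $n/k^{5A/2}$, which is at most half the weight of $B$. Each of
its members has weight at most $n/k^{5A}$. So at least $k^{3A}/2=k^{48d}/2$ of its
members meet $B$. Apply Corollary~\ref{paths-cor}(ii) with $Y:=N(B)$ and $m:=k$. By
(d) for $k^5$, at most $k+(k^{4d}+1)k^{5d}$ members meet $N(B)$, or $Q$, or one of
the resulting paths. So some member $B'$ meets $B$ and none of these. Now
$B'\subseteq B$, and $B'$ is inseparable in $H-N(B)$. Since $H[B]$ is a component
of $H-N(B)$, also $B'$ is inseparable in $H[B]$.

\medskip
\noindent(b) Take $B'$ as in (a), for any $Q$. By Lemma~\ref{cut-lem}, with
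$m:=k^5$, some subgraph $H'$ of $H[B']$ is a gadget of weight at least
$n/k^{10A+10d}\ge n/k^{11A}$. This weight is less than $n$, and it is at least 3,
since $n\ge k^{20A}$. Also, $V(H')$ is inseparable in $H[B]$. By the minimality of
$n$, some cycle of $H[B]$ has weight at least $(n/k^{11A})^c$.

\medskip
\noindent(c) First suppose that $k^{125}$ is not a scale, so $n<k^{500A}$. Let the
anchor of each tile be one of its marked vertices. By~\eqref{path-eq}, each path
contains at most $10n^c<10k^{0.008}<k^{1/20}$ distinct anchors.

Now suppose that $k^{125}$ is a scale. In each $k$-tile $B$, use (a) to choose a
$k^5$-tile $B'$ that is inseparable in $H[B]$. It is connected and has weight at
least 2, so we can take an edge of $H[B']$ as the anchor of $B$. Suppose that a
path $Q$ contains the anchors of more than $k^{1/20}$ disjoint $k$-tiles, and let
$B$ be one of these tiles. By (a) for $k^5$, the tile $B'$ contains a $k^{25}$-tile
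that avoids $Q$. By (b) for $k^{25}$, that tile contains a cycle $C$ of weight at
least $n^c/k^{275Ac}=n^c/k^{0.0044}$.

Both $C$ and $Q$ have at least two vertices in $B'$, which is inseparable in
$H[B]$. So Menger's Theorem gives two disjoint paths in $H[B]$ from $C$ to $Q$.
Together with the heavier arc of $C$, they form an ear of $Q$ in $H[B]$ with at
least half the weight of $C$. The ears from different tiles are disjoint. By
Lemma~\ref{ear-lem}, some path of $H$ has weight at least
$$k^{1/60}\cdot\frac{n^c}{2k^{0.0044}}\ge\frac{k_0^{0.01}}2\,n^c=32n^c.$$
This contradicts~\eqref{path-eq}.

\medskip
\noindent(d) Take a family of disjoint $k$-tiles that all meet a path $Q$. Apply
Lemma~\ref{sep-lem} to $Q$ and the anchors of these tiles, with $q:=k^{1/20}$. No
tile in the family lies in a set $B_i$, so each meets $S$. Thus their number is at
most $2(4k^{3/20})^{2d}\le k^d$.

\medskip
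\noindent(e) We first choose some disjoint connected sets, called \emph{atoms},
each with an anchor. If $k^5$ is a scale, then the atoms are the $k^5$-tiles from
(e), with the anchors from (c). Otherwise, the atoms and their anchors are the
single marked vertices; here $n<k^{20A}$, so $10n^c\le k^{1/4}$. In both cases:
\begin{itemize}
\item each atom has weight at most $n/k^{2A}$;
\item at most $n/k^{2A}$ marked vertices lie in no atom; and
\item no path of $H$ contains more than $q:=k^{1/4}$ of the anchors.
\end{itemize}
Note that $m:=4q^3\le k/4$.

We now describe how to \emph{split} a vertex set $B$ with $|N(B)|\le k$. We halve
its neighborhood as well as its weight, as is usual when building tree
decompositions~\cite{RS}. Use Lemma~\ref{half-lem} to choose a path $Q$ for the
marked vertices of $B$, and a path $Q'$ for $N(B)$. Applying Lemma~\ref{sep-lem} to
$Q$ gives sets $B_i$ and $S$, and applying it to $Q'$ gives sets $B'_j$ and $S'$.
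The \emph{parts} of $B$ are the vertex sets of the components of the graphs
$H[D_{ij}]$, where $D_{ij}:=B\cap B_i\cap B'_j$. They are disjoint. By the choice
of $Q$, each has at most half the weight of $B$. Further,
$$N(D_{ij})\subseteq N(B_i)\cup N(B'_j)\cup\bigl(N(B)\cap B'_j\bigr).$$
By the choice of $Q'$, this gives $|N(D_{ij})|\le k/4+k/4+k/2=k$. So each part has
at most $k$ neighbors. By Corollary~\ref{paths-cor}(i), with $Y:=N(D_{ij})$, each
$D_{ij}$ gives at most $k^{2d}$ parts. Thus $B$ has at most $k^{6d}$ parts.

To split $B$, we replace it by its parts of weight at least $n/k^{2A}$. By
Lemma~\ref{sep-lem}(iii), each atom that meets $B$ and avoids $N(B)\cup S\cup S'$
lies in a part. At most $k+4k^{2d}\le k^{6d}$ atoms meet $N(B)\cup S\cup S'$.
Counting these atoms and the discarded parts, we see that a split loses at most
$2k^{6d}n/k^{2A}$ marked vertices that lie in atoms.

Start with the single set $V(H)$. In each round, split every current set of weight
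more than $n/k^A$. A round has at most $k^A$ splits, and the process ends within
$\lceil A\log_2k\rceil\le k^d$ rounds. The final sets are disjoint $k$-tiles, and
the weight that they leave uncovered is at most
$$\frac n{k^{2A}}+k^{A+d}\cdot\frac{2k^{6d}n}{k^{2A}}\le\frac{3n}{k^{9d}}
\le\frac n{k^{A/2}}.$$
This proves (e), and the lemma.
\end{proof}

All that remains is to join two cycles by three paths. This step is standard; for
example, Segal and Verstraete~\cite{SV} use it to find long cycles in tough graphs.

\begin{proof}[Proof of Theorem~\ref{gadget-thm}]
By Lemma~\ref{tile-lem}(e), there are two disjoint $k_0$-tiles. By
Lemma~\ref{tile-lem}(b), they contain cycles $C_1$ and $C_2$, each of weight at
least $n^c/2^{6600Ac}>0.9n^c$. Each cycle has at least three vertices, and $V(H)$
is inseparable in $G$. So Menger's Theorem gives three disjoint paths in $G$ from
$C_1$ to $C_2$, with no inner vertices on these cycles. For each two of the paths,
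form a cycle by adding the arcs of $C_1$ and $C_2$ that join their ends and pass
through the ends of the third path. Every vertex of $C_1\cup C_2$ lies in at least
two of these three cycles. So one of them has weight more than
$\frac23\cdot1.8n^c>n^c$, a contradiction.
\end{proof}

\section{Polytopes with Short Cycles and Two Conjectures}
\label{short-sec}

The upper bound in Theorem~\ref{main-thm} is trivial for $d=3$. For $d\ge4$ we
prove it with any prescribed connectivity. We use the construction of
Pineda-Villavicencio~\cite{PV}, which gives $O(\sqrt n)$. Our only change is to
start from a cyclic polytope rather than a stacked one.

\begin{thm}
\label{upper-thm}
Fix $r\ge d\ge4$. For infinitely many $n$, there is a simplicial $d$-polytope with
$n$ vertices, with connectivity $r$, and with circumference
$O(n^{1/\lfloor d/2\rfloor})$.
\end{thm}

\begin{proof}
For $m>r$, let $R$ be a cyclic $(d-2)$-polytope with $m$ vertices, and let $D$ be
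an $m$-gon. Their direct sum is a simplicial $d$-polytope with one facet
$\conv(F\cup f)$ for each facet $F$ of $R$ and each edge $f$ of $D$. Stack a new
vertex $p_{F,f}$ on each of these $\Theta(m^{\lfloor d/2\rfloor})$ facets. Apart
from the ends of $f$, the vertices of the facets that now contain $f$ are exactly
the vertices of $R$ and the vertices $p_{F,f}$, over all $F$. No facet contains two
edges of $D$.

A stellar subdivision of an edge $uv$ replaces each facet containing $uv$ by two
facets, in which a new vertex takes the place of $u$ or of $v$. The result is again
a simplicial polytope~\cite{ES}, and $uv$ is the only edge lost. By repeating this,
replace each edge $f$ of $D$ with a path on $r-d+2$ vertices. Each $p_{F,f}$ is now
adjacent exactly to the vertices of this path and the $d-2$ vertices of $F$. So the
vertices $p_{F,f}$ are independent, and each has degree $r$. The other $m(r-d+2)$
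vertices are spanned by a complete bipartite graph between $R$ and the subdivided
polygon, and both of its sides have more than $r$ vertices. Thus the connectivity
is $r$. Each cycle has length at most $2m(r-d+2)$, while
$n=\Theta(m^{\lfloor d/2\rfloor})$.
\end{proof}

So, for every $r\ge d\ge4$, the simplicial $d$-polytopes of connectivity $r$ also
have shortness exponent between $1/(10^6d)$ and $1/\lfloor d/2\rfloor$. We know of
no construction that beats both the Moon--Moser polytopes and
Theorem~\ref{upper-thm}, and we expect that none exists.

\begin{conj}
\label{conj1}
For each $d\ge4$, we have $\sigma_d=\min\{\log_d2,\ 1/\lfloor d/2\rfloor\}$.
\end{conj}

Our proof loses a constant factor in the exponent in Lemma~\ref{ear-lem}, and again
when passing between scales. So Conjecture~\ref{conj1} will need new ideas. A
natural first step is its asymptotic form.

\begin{conj}
\label{conj2}
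As $d\to\infty$, we have $\sigma_d=(2+o(1))/d$.
\end{conj}

{\footnotesize
\begin{thebibliography}{99}

\bibitem{barnette} D. Barnette. Trees in polyhedral graphs.
\emph{Canad. J. Math.}, 18:731--736, 1966.

\bibitem{BL} J. A. Bondy and S. C. Locke. Relative lengths of paths and cycles in
3-connected graphs. \emph{Discrete Math.}, 33:111--122, 1981.

\bibitem{CY} G. Chen and X. Yu. Long cycles in 3-connected graphs.
\emph{J. Combin. Theory Ser. B}, 86:80--99, 2002.

\bibitem{CYZ} G. Chen, X. Yu, and W. Zang. The circumference of a graph with no
$K_{3,t}$-minor, II. \emph{J. Combin. Theory Ser. B}, 102:1211--1240, 2012.

\bibitem{CGGGLS} M. Chudnovsky, J. Geelen, B. Gerards, L. Goddyn, M. Lohman, and
P. Seymour. Packing non-zero $A$-paths in group-labelled graphs.
\emph{Combinatorica}, 26:521--532, 2006.

\bibitem{clarkson} K. L. Clarkson. A randomized algorithm for closest-point
queries. \emph{SIAM J. Comput.}, 17:830--847, 1988.

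\bibitem{CLLS} D. W. Cranston, B. Lidick\'y, X. Liu, and A. Shantanam. Planar
Tur\'an numbers of cycles: a counterexample. \emph{Electron. J. Combin.}, 29(3),
2022.

\bibitem{ES} G. Ewald and G. C. Shephard. Stellar subdivisions of boundary
complexes of convex polytopes. \emph{Math. Ann.}, 210:7--16, 1974.

\bibitem{grunbaum} B. Gr\"unbaum. \emph{Convex Polytopes}. Springer, second
edition, 2003.

\bibitem{GM} B. Gr\"unbaum and T. S. Motzkin. Longest simple paths in polyhedral
graphs. \emph{J. London Math. Soc.}, 37:152--160, 1962.

\bibitem{GW} B. Gr\"unbaum and H. Walther. Shortness exponents of families of
graphs. \emph{J. Combin. Theory Ser. A}, 14:364--385, 1973.

\bibitem{JW} B. Jackson and N. C. Wormald. Longest cycles in 3-connected graphs of
bounded maximum degree. In \emph{Graphs, Matrices, and Designs}. Dekker, 1993.

\bibitem{KKM} N. Kakimura, K. Kawarabayashi, and D. Marx. Packing cycles through
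prescribed vertices. \emph{J. Combin. Theory Ser. B}, 101:378--381, 2011.

\bibitem{MM} J. W. Moon and L. Moser. Simple paths on polyhedra.
\emph{Pacific J. Math.}, 13:629--631, 1963.

\bibitem{PV} G. Pineda-Villavicencio. Connectivity, toughness, and hamiltonicity of
simplicial polytopes. arXiv:2610.12836, 2026.

\bibitem{RS} N. Robertson and P. D. Seymour. Graph minors. XIII. The disjoint paths
problem. \emph{J. Combin. Theory Ser. B}, 63:65--110, 1995.

\bibitem{SV} L. Segal and J. Verstraete. Polynomial length cycles in tough graphs.
arXiv:2609.16398, 2026.

\bibitem{ziegler} G. M. Ziegler. \emph{Lectures on Polytopes}. Springer, 1995.

\end{thebibliography}}

\end{document}
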